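\documentclass[a4paper]{article}
\usepackage[a4paper,hmargin=2.6cm,vmargin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Goldstone Mode of the Quantum Heisenberg Ferromagnet\\ at Fixed Spin and Positive Temperature}
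\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spin-wave theory predicts that the transverse correlations in the ordered phase of the quantum Heisenberg ferromagnet decay like $|x|^{2-d}$. We prove this, as an exact asymptotic law for $|x|\to\infty$, in every dimension $d\ge3$, for every spin and at every sufficiently low fixed temperature. The amplitude defines a positive spin stiffness, which approaches its spin-wave value as the temperature goes to zero.

The model is not reflection positive. The main step is an infrared bound with asymptotically sharp constant, valid in the mean on every momentum scale. We derive it from a representation of the two-point function by a random walk in a divergence-free random environment, and we then homogenize this walk.
\end{abstract}

\section{Introduction and Main Result}
Fix a dimension $d\geq3$ and a spin $S\in\{\frac12,1,\frac32,\dots\}$. On the torus $\Lambda=(\Z/L\Z)^d$, the Heisenberg ferromagnet in a field $h>0$ has the Hamiltonian
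\[
H=\sum_{\langle x,y\rangle}\big(S^2-S_x\cdot S_y\big)+h\sum_x\big(S-S^3_x\big),
\]
where each nearest neighbour bond is counted once and $S_x=(S^1_x,S^2_x,S^3_x)$ are spin-$S$ matrices. Let $\langle\cdot\rangle$ be its Gibbs state at inverse temperature $\beta$. A \emph{plus state} $\langle\cdot\rangle_+$ is any limit obtained at fixed $\beta$ by sending first $L\to\infty$ and then $h\downarrow0$, along subsequences. Our subject is the behaviour of the correlations of a plus state at large distance.

\medskip

Bloch's theory \cite{Bloch} replaces the excitations of $H$ by free bosons of energy
\[
E(k)=h+S\varepsilon(k),\qquad \varepsilon(k)=\sum_{\mu=1}^d2(1-\cos k_\mu).
\]
For $h=0$ these bosons have no gap, and the theory predicts
\begin{equation}\label{eq:prediction}
\langle S^1_0S^1_x\rangle_+\approx S\int_{[-\pi,\pi]^d}\frac{\di^dk}{(2\pi)^d}\,\frac{e^{\ii k\cdot x}}{e^{\beta S\varepsilon(k)}-1}\sim\frac{c_d}{\beta|x|^{d-2}},\qquad c_d=\frac{\Gamma(d/2-1)}{4\pi^{d/2}}.
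\end{equation}
The bosons do interact \cite{Dyson}, and at positive temperature their density is positive. It is nevertheless expected \cite{HH} that the interaction changes only the amplitude in \eqref{eq:prediction}, however large $|x|$ is.

Rigorous work began with the free energy. Its leading order is known for large spin \cite{CG}, for fixed spin \cite{CGS}, and now also in two dimensions \cite{Klippel}. Benedikter \cite{Benedikter} obtained the first interaction correction as an upper bound for $S\to\infty$. Such estimates control correlations only up to a distance which is a power of $\beta$. For classical spins all distances are covered by the infrared bound of \cite{FSS}, and at low temperature the asymptotics follow from the renormalization group \cite{BO}. Dyson, Lieb and Simon \cite{DLS} extended the infrared bound to quantum antiferromagnets. They had to leave it open for the ferromagnet, where reflection positivity fails \cite{Speer}.

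Even the existence of spontaneous magnetization was proved only this year, by OpenAI \cite{Ord}. The companion papers establish Bloch's $T^{3/2}$ law \cite{BL}, its first lattice correction \cite{Lat}, and the distribution of the total spin in zero field \cite{Sph}. The last of these contains a variance estimate on the scale $R$ in a field of order $R^{-5/2}$, which is the closest precursor of Theorem \ref{thm:ir} below. At fixed $h>0$ the transverse correlations decay exponentially \cite{BU}. To our knowledge, the power law \eqref{eq:prediction} had not been proved for any finite spin or positive temperature.

\begin{thm}[Goldstone law]\label{thm:main}
There are $\beta_0$ and $C$, depending only on $d\ge3$ and $S$, such that the following holds for $\beta\geq\beta_0$. Every plus state has magnetization $m=\langle S^3_0\rangle_+\geq S-C\beta^{-d/2}$, and
\[
\langle S^1_0S^1_x\rangle_+=\langle S^2_0S^2_x\rangle_+=\frac{m^2}{\beta\rho}\,\frac{c_d+o(1)}{|x|^{d-2}}\qquad\text{as }|x|\to\infty,
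\]
where the constant $\rho$ (the spin stiffness) satisfies $0<S^2-C\beta^{-d/4}\leq\rho\leq S^2$.
\end{thm}

Behind this theorem is a finite-volume estimate. With $S^\pm=S^1\pm\ii S^2$, put
\[
\lambda=\langle S-S^3_0\rangle,\qquad G(x)=\frac{\langle S^-_0S^+_x\rangle}{2S},\qquad
\chi(k)=\frac1{2S}\sum_xe^{\ii k\cdot x}\int_0^\beta\langle e^{tH}S^+_xe^{-tH}S^-_0\rangle\,\di t .
\]
Thus $\chi$ is the transverse susceptibility, which equals $1/E(k)$ for free bosons, and $\langle S^1_0S^1_x\rangle=SG(x)$ for $x\ne0$. We abbreviate
\[
q=1-\lambda/S,\qquad g(x)=(1+|x|)^{2-d},\qquad h_*=\beta^{-1}\log^2\beta .
\]

\begin{thm}[Infrared bound]\label{thm:ir}
Let $\beta\geq\beta_0$, $L\geq L_0(\beta)$ and $L^{-2}\leq h\leq h_*$. Then $\lambda\le C\beta^{-d/2}$, and for all $k$
\begin{equation}\label{eq:ir}
\frac{q^2}{E(k)}\leq\chi(k)\leq\frac1{E(k)}+\hat\Theta(k),
\end{equation}
where $\hat\Theta\geq0$ is the Fourier transform of a function with $|\Theta(x)|\leq C\beta^{-d/4}g(x)$.
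\end{thm}

Pairing $\Theta$ with the lattice heat kernel at time $r^{-2}$ gives
\begin{equation}\label{eq:mean}
\frac1{|\Lambda|}\sum_{|k|\leq r}\hat\Theta(k)\leq C\beta^{-d/4}r^{d-2}\qquad(L^{-1}\leq r\leq1).
\end{equation}
So on every momentum scale $r\geq\sqrt h$, the mean relative error of spin-wave theory is $O(\beta^{-d/4})$.

\begin{rems}
\begin{enumerate}
\item The longitudinal correlation is smaller. By \eqref{eq:nn} below, $|\langle S^3_0S^3_x\rangle-\langle S^3_0\rangle^2|\leq2\lambda G(x)+G(x)^2$ for $x\neq0$.
\item Theorem \ref{thm:ir} also controls the real-time dynamics. By \eqref{eq:width} below and \eqref{eq:mean}, the spectral line of a spin wave lies at $E(k)$, with a root mean square relative width $O(\beta^{-d/8})$ on every scale $r\geq\sqrt h$.
\item We do not prove the pointwise bound $\chi(k)\leq1/(S\varepsilon(k))$ sought in \cite{DLS}. We also do not show that $\rho$ is the same for all plus states.
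\end{enumerate}
\end{rems}

\section{Proof}
Several tools come from \cite{Ord,BL,Sph}: exposing a part of the random loops, replacing the rest by a Markov walk through an identity for minors, using stable polynomials to bound the probability of sparse sets of obstacles, and routing around the obstacles. We give them in the form needed here and do not use the main theorems of those papers.

We first write $G$ and $\chi$ exactly as averaged Green functions. Next we show that a weak infrared bound makes the obstacles rare, and that rare obstacles imply a stronger infrared bound. Continuity in $h$ then gives Theorem \ref{thm:ir}. Finally we let $h\downarrow0$ and apply a homogenization result, which is proved in the Appendix.

The constants $C,c>0$ depend only on $d$ and $S$ unless stated otherwise. We always assume that $\beta$ is large, $L\geq L_0(\beta)$ and $L^{-2}\leq h\leq h_*$. We set $z=e^{-\beta h}$ and $p=\beta^{-d/2}$.

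\subsection{Representing the Correlations by a Random Walk}
Replace each spin by $2S$ spins $\frac12$, called \emph{slots}. We write $i\in x$ if the slot $i$ belongs to the site $x$, $j-i$ for the difference of the sites, and $i\sim j$ if the sites are neighbours. Let $\sigma^\pm_i$ be the raising and lowering operators, $n_i=\sigma_i^-\sigma_i^+$, and $T_{ij}$ the transposition. Then $H$ is the restriction of
\[
\tfrac12\sum_{\{i,j\}:\,i\sim j}(1-T_{ij})+h\sum_in_i
\]
to the vectors that are symmetric at each site. The function $G_{ij}=\langle\sigma^-_i\sigma^+_j\rangle$ satisfies $|G_{ij}|\leq G_{ii}=\lambda/2S$. For slots at different sites it equals $G(j-i)/2S$.

We recall the loop representation \cite{Toth93,Nachtergaele}. On each pair $i\sim j$ put a Poisson process of \emph{bridges} with rate $\frac12$ on $[0,\beta)$. At each site put a uniform permutation of the slots at time $0$. Take all of these independent and extend them $\beta$-periodically. A \emph{line} moves forward in time, crosses every bridge it meets and follows the permutations. Modulo $\beta$ the lines form loops $\gamma$, and $|\gamma|$ denotes the number of periods of $\gamma$.

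A trace is now an average over this picture of a sum over occupation numbers $0,1$. These are constant along lines, except at inserted operators $\sigma^\pm$, and each unit of occupied time carries a factor $e^{-h}$. In particular a loop without insertions has the weight
\[
1+z^{|\gamma|}=(1-z^{|\gamma|})+2z^{|\gamma|}.
\]
Accordingly we let each loop be \emph{marked}, with weight $1-z^{|\gamma|}$, or \emph{unmarked}, with weight $2z^{|\gamma|}$. Call the resulting probability measure $\Pp$. The occupation numbers are recovered by leaving the marked loops empty and occupying each unmarked loop with probability $\frac12$. Let $\Gamma$ be the collection of unmarked loops, and $A_t$ the set of slots that are marked at time $t$.

Given $\Gamma$, \emph{the walk} is the following Markov process, which lives on $A_t$ at time $t$.
\begin{itemize}
\item It jumps to each adjacent marked slot with rate $\frac12$ (a \emph{free} step).
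\item When an unmarked line jumps onto its slot, it moves to the vacated slot (a \emph{forced} step).
\item At the times $\beta\Z$ it moves to a uniformly chosen marked slot of the same site.
\end{itemize}
Its transition matrices $M_{s,t}$ are doubly stochastic from $A_s$ to $A_t$, and we extend them by zero. The time-reversed walk is of the same kind. For a fixed time $\tau$ we write
\[
A=A_\tau,\qquad M=M_{\tau,\tau+\beta},\qquad R=1_A+\sum_{n\geq1}z^nM^n .
\]

\begin{lem}\label{lem:rep}
For every $\tau$ the following holds.
\begin{enumerate}
\item $G_{ij}=\E[(R-1_A)(i,j)]$. Moreover, with $f_i=e^{\ii k\cdot x}$ for $i\in x$,
\[
\chi(k)=\frac1{2S|\Lambda|}\,\E\sum_i\bar f_i\,v_i(\tau),\qquad v(\tau)=\int_0^\infty e^{-ht}M_{\tau,\tau+t}f\,\di t .
\]
\item For four distinct slots, $\E|R(i,j)R(i',j')-R(i,j')R(i',j)|\leq\langle\sigma^-_i\sigma^-_{i'}\sigma^+_j\sigma^+_{j'}\rangle$.
\item If $F(\Gamma)\geq0$ is increasing with respect to inclusion, then $\E[F\,R(i,i)]\leq\E F$.
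\end{enumerate}
\end{lem}

\begin{proof}
In the unweighted picture, reveal the lines starting from a fixed set of slots during one period. The bridges between the other slots remain Poisson, and the site permutations are completed by uniform bijections (see \cite[Proposition 4.1]{Ord}). Let $\pi_{s,t}$ be the matrix of the resulting bijection $A_s\to A_t$. Its mean is $M_{s,t}$ when $t-s\le\beta$. Put $\pi=\pi_{\tau,\tau+\beta}$. Then $\Pp(\,\cdot\,|\Gamma)$ is this law, weighted by
\[
\prod_{\gamma\notin\Gamma}(1-z^{|\gamma|})=\det(1-z\pi).
\]

Before weighting, the mean of each minor of $\pi_{s,t}$ is the same minor of $M_{s,t}$ (compare \cite{AK,DLM,Ord}). Indeed, this holds for a fixed bijection. It holds for a transposition applied with some probability, because minors are affine in rank-one directions. By Cauchy--Binet it passes to independent products and their limits, which include the Poisson exchanges and the uniform bijections.

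Let $\mathcal R=(1-z\pi)^{-1}$. A minor of $\mathcal R$ times $\det(1-z\pi)$ is, up to sign, the complementary minor of $1-z\pi$. Hence the conditional expectation of any minor of $\mathcal R$ given $\Gamma$ is the same minor of $R$. Next write $\pi=\pi_1\pi_2$ with $\pi_1=\pi_{\tau,\tau+t}$, and let $Y$ be any fixed matrix. Then $\det(1-\pi_1(z\pi_2+sY))$ is bilinear in the minors of the independent matrices $\pi_1,\pi_2$. Differentiating its mean at $s=0$ gives $\E[\mathcal R\pi_1|\Gamma]=RM_{\tau,\tau+t}$ for $0<t\leq\beta$.

(i) The entry $e^{-ht}(\mathcal R\pi_1)(i,j)$ vanishes unless $(i,\tau)$ and $(j,\tau+t)$ lie on the same marked loop $\gamma$. In that case it equals $e^{-hu}/(1-z^{|\gamma|})$, where $u$ is the duration of the arc from the first point to the second. The denominator cancels the weight of $\gamma$. Summing over the types of the other loops, we obtain the loop expansion with $\sigma^-$ inserted at $(i,\tau)$ and $\sigma^+$ at $(j,\tau+t)$. Taking $t=\beta$ gives $G_{ij}$. Summing over slots and integrating over $t$ gives $\chi$.

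(ii) Consider the corresponding $2\times2$ minor of $\mathcal R$. It vanishes unless two disjoint marked arcs lead from $\{i,i'\}$ to $\{j,j'\}$. In that case its modulus is $e^{-hu}$, where $u$ is the total duration of the arcs, divided by the weights of the one or two loops containing them. So the mean of its modulus is the four-point function, and Jensen's inequality applies.

(iii) Multiplication by $\mathcal R(i,i)$ gives the loop $\gamma$ through $(i,\tau)$ the weight $1=(1-z^{|\gamma|})+\frac12\cdot2z^{|\gamma|}$, without counting it in $\Gamma$. Therefore
\[
\E[F\,R(i,i)]=\E[F(\Gamma)1_{i\in A}]+\tfrac12\E[F(\Gamma\setminus\{\gamma\})1_{i\notin A}]\leq\E F.\qedhere
\]
\end{proof}

The walk can be trapped by unmarked lines, so $R(i,i)$ can be of order $1/h$. Part (iii) will control these traps uniformly in $h$.

Let $J_\mu(x)$ be the net number of jumps of unmarked lines from $x$ to $x+\mathbf e_\mu$ in one period.

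\begin{lem}\label{lem:bridges}
Under $\Pp$, the factorial moment measures of the bridges are at most those of a Poisson process with rate $1$. Moreover $\|\sum_x\theta(x)\cdot J(x)\|_{L^n(\Pp)}\leq C_{n,\beta}\|\theta\|_2$ for all real $\theta$ and all $n$.
\end{lem}
\begin{proof}
Adding a bridge joins two loops or splits one. Since $1+ab\leq(1+a)(1+b)\leq2(1+ab)$ on $[0,1]^2$, the weight $\prod_\gamma(1+z^{|\gamma|})$ is at most doubled. Mecke's formula gives the first claim.

The current of the occupied loops has conditional mean $J/2$ given $\Gamma$. So Jensen's inequality gives $\E e^{\sum\theta\cdot J/2}\leq\tr e^{-\beta H_\theta}/\tr e^{-\beta H}$, where $H_\theta$ has its hopping terms multiplied by $e^{\pm\theta_\mu(x)}$. For $\|\theta\|_2\leq1$ the Hermitian part of $H_\theta$ differs from $H$ by at most $C$ in norm. The standard inequality $|\tr e^X|\leq\tr e^{(X+X^*)/2}$ then bounds the ratio by $e^{C\beta}$. Apply this to $\pm\theta$ and use homogeneity.
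\end{proof}

\begin{lem}[Correlation inequalities]\label{lem:corr}
For a nonempty set $X$ of slots, and for distinct slots $i,i',j,j'$,
\begin{gather}
\Pp(X\cap A=\emptyset)\leq\Big(\frac2{|X|}\sum_{a,b\in X}G_{ab}\Big)^{|X|},\label{eq:sparse}\\
\langle\sigma^-_i\sigma^-_{i'}\sigma^+_j\sigma^+_{j'}\rangle\leq(G_{ij}+G_{ij'})(G_{i'j}+G_{i'j'}),\label{eq:four}\\
(G_{ii}-G_{ii'})^2\leq\langle n_in_{i'}\rangle\leq(G_{ii}+G_{ii'})^2,\qquad|\Pp(i,i'\in A)-q^2|\leq CG_{ii'}.\label{eq:nn}
\end{gather}
\end{lem}
\begin{proof}
A complex polynomial is \emph{stable} if it does not vanish when all variables lie in the open upper half-plane. Up to the zero polynomial, stability is preserved by identifying variables, differentiating, substituting real values and taking limits. For multi-affine polynomials it is also preserved by $(1-s)+sT_{ij}$ with $0\leq s\leq1$. See \cite{BBL,Wagner} for these facts. Put
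\[
P(u,w)=\Big\langle\prod_i(1+u_i\sigma^-_i)\prod_i(1+w_i\sigma^+_i)\Big\rangle .
\]
We claim that $P(-u,w)$ is stable.

Identify vectors with multi-affine polynomials in variables $\xi_i$, so that $\sigma^+_i=\partial_{\xi_i}$. Then, for any operator $O$,
\[
\tr O=\prod_i(\partial_{\xi_i}+\partial_{y_i})\;O\prod_i(\xi_i+y_i)\Big|_{\xi=y=0}.
\]
The operators $1+w\sigma^+$, $1-u\sigma^-$ and $z^{n}$ send $\psi(\xi)$ to $\psi(\xi+w)$, $(1-u\xi)\psi(\xi/(1-u\xi))$ and $\psi(z\xi)$. For $u,w$ in the upper half-plane all three preserve stability. The remaining factors of the Gibbs state are limits of products of operators $(1-s)+sT_{ij}$. Since $P(0,0)=1$, the claim follows.

Conservation of $\sum_in_i$ gives $P(-s1_X,s1_X)=F(-s^2)$ for a polynomial $F$. By stability, $F(t)=\prod_{n=1}^{|X|}(1+\nu_nt)$ with $\nu_n\geq0$. Comparing coefficients,
\[
\sum_n\nu_n=\sum_{a,b\in X}G_{ab},\qquad\prod_n\nu_n=\Big\langle\prod_{a\in X}n_a\Big\rangle\geq2^{-|X|}\,\Pp(X\cap A=\emptyset).
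\]
The inequality of arithmetic and geometric means yields \eqref{eq:sparse}.

A real stable polynomial $1-bu_i-b'u_{i'}+au_iu_{i'}$ has $a\leq bb'$. Apply this to $P(-u,w)$ with $u$ supported on $\{i,i'\}$. The choice $w=\delta_j+\delta_{j'}$ gives \eqref{eq:four}, and $w=\delta_i\pm\delta_{i'}$ gives the first part of \eqref{eq:nn}. Finally, $\Pp(i\notin A)=2G_{ii}=1-q$. The difference $4\langle n_in_{i'}\rangle-\Pp(i,i'\notin A)$ is the probability that $i,i'$ lie on the same unmarked loop, which is at most $2G_{ii'}$.
\end{proof}

\subsection{Controlling the Obstacles}
For the time being we assume
\begin{equation}\label{eq:H}
\lambda\leq C_1p,\qquad\sum_{x,y}\varphi_x\varphi_yG(x-y)\leq\beta^{-2/3}\sum_{x,y}\varphi_x\varphi_y\,g(x-y)\quad\text{for all }\varphi\geq0 .
\end{equation}
The constant $C_1=C_1(d,S)$ will be fixed in Section \ref{sec:ir}.

Let $\ell=2\lceil C_0\beta\rceil$ with $C_0$ large. Partition $\Lambda$ into a grid of \emph{blocks} with side lengths $\ell$ or $\ell+1$. Shift the grid by an independent uniform vector, so that everything remains translation invariant in law. Geometric notions refer to the periodic extension to $\Z^d$. Distances between blocks are measured in the maximum norm of the block lattice, and blocks at distance $1$ are \emph{$*$-adjacent}. Let $Q^*$ be the union of the blocks within distance $3$ of the block $Q$.

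By Menger's theorem, any two sites of $\Z^d$ are joined by $2d$ internally disjoint paths. Fix $r_0\ge 2d$ so that these paths can be chosen within a set of diameter $r_0$ whenever the graph distance of the sites is at most $2d$.

Fix $\tau$, and call a site \emph{dirty} if one of its slots is unmarked at time $\tau$. A block $Q$ is \emph{bad} if one of the following occurs.
\begin{itemize}
\item[(a)] $Q^*$ contains $2d$ dirty sites within distance $r_0$ of each other.
\item[(b)] An unmarked line crosses a bridge in $Q^*$ during $(\tau,\tau+\beta^{-d^2}]$.
\item[(c)] $Q^*$ contains a nearest neighbour path with $\ell$ steps, made at times $t_1<\dots<t_\ell<t_1+\beta$, such that at least half of the steps agree in edge and time with bridges used by $\Gamma$.
\end{itemize}

Fill each $*$-connected cluster of bad blocks by adding the bounded components of its complement. The maximal filled clusters are the \emph{holes}, and $\cU$ is the union of the blocks outside all holes. The exterior $*$-boundary of a finite $*$-connected set is connected by nearest neighbour steps \cite{Timar}. For a hole this boundary lies in $\cU$, by maximality. Let $U$ be the set of slots of $A$ in blocks within distance $1$ of $\cU$. In block units, put
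\[
N_x=1+\sup_{\text{holes }\cK}\frac{\operatorname{diam}\cK}{1+\operatorname{dist}(x,\cK)^{1/2}} .
\]
On the \emph{exceptional event} that some bad cluster has diameter larger than $\sqrt L$, we put instead $\cU=U=\emptyset$ and $N_x=L$. Both $N_x$ and $1_{x\notin\cU}$ are increasing in $\Gamma$.

\begin{lem}\label{lem:holes}
Assume \eqref{eq:H} and let $\eta=\beta^{d-d^2}$. Then $\E N_x^n\leq C_n$ and $\E[1_{x\notin\cU}N_x^n]\leq C_n\eta$ for all $n$.
\end{lem}
\begin{proof}
Consider first a single block. By \eqref{eq:sparse}, (a) has probability at most $C\ell^d\lambda^{2d}\leq C\eta$. By Lemma \ref{lem:bridges}, (b) has probability at most $C\ell^d\beta^{-d^2}\le C\eta$. For $C_0$ large, the probability of (c) is at most
\[
C\ell^d(4d)^\ell\,\frac{(8S^2\beta)^{\ell/2}}{(\ell/2)!}\leq e^{-\ell}.
\]
The bounds for (b) and (c) multiply over blocks whose sets $Q^*$ are disjoint.

For large clusters we use a tree embedding as in \cite{Rath}. Call a point of $100^n\Z^d$ in the block lattice \emph{$n$-bad} if a $*$-path of bad blocks joins the spheres of radii $100^n$ and $2\cdot100^n$ around it. For $n\ge1$ such a path produces two $(n-1)$-bad points, next to its crossings of the spheres of radii $1.2\cdot100^n$ and $1.8\cdot100^n$. Iterating, we obtain $2^n$ bad blocks indexed by the leaves of a binary tree. There are at most $C^{2^n}$ possible families. Two blocks whose branches separate at level $l\geq1$ are at distance at least $\frac12100^l$.

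Suppose that $n'$ given blocks of such a family satisfy (a). Choose $2d$ witnessing slots near each of them, which can be done in at most $(C\ell^d)^{n'}$ ways. The resulting set $X$ obeys
\[
\max_{i\in X}\sum_{j\in X}g(j-i)\leq C\sum_{l\geq0}2^l100^{-l}\leq C.
\]
By \eqref{eq:sparse} and \eqref{eq:H}, this event has probability at most $(C\ell^d\beta^{-4d/3})^{n'}\leq(C/\beta)^{n'}$.

Either half of the $2^n$ blocks satisfy (a), or half of them satisfy (b) or (c). Hence a given block lies in a bad cluster of diameter at least $t$ with probability at most $\beta^{-t^c}$, for $C\leq t\leq\sqrt L$. If $N_x\geq t+1$, then some cluster of diameter $D\geq t$ lies within distance $2D^2$ of $x$, unless the exceptional event occurs. A union bound gives $\Pp(N_x\geq t)\leq\beta^{-t^c}$ for $t\geq C$, with a smaller $c$.

So there is a constant $t_1$ with $\E[N_x^n;N_x>t_1]\leq C_n\eta$. If $N_x\leq t_1$ and $x\notin\cU$, there is a bad block within bounded distance of $x$. This has probability at most $C\eta$.
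\end{proof}

A \emph{safe path} is a path of adjacent slots of $A$ that stays within block distance $2$ of $\cU$. We say that the walk \emph{visits} $U$ if it is in $U$ at a time in $\tau+\beta\Z$.

\begin{lem}\label{lem:geometry}
Outside the exceptional event, the following holds for all sites $x$ and all $r\geq1$.
\begin{enumerate}
\item There is a slot of $U$ within distance $C\ell N_x$ of $x$. Any two slots of $U$ within distance $r\ell$ of $x$ are joined by a safe path of length at most $C\ell(rN_x)^C$. If $x\in\cU$, there is a slot of $U$ within distance $1$ of $x$, and any two within distance $2$ are joined by a safe path of length at most $C$.
\item Start the walk, or the reversed walk, at $x$ at any time. The probability that it reaches distance $r\ell$ before its next visit to $U$ is at most $C\exp(-c\sqrt r/N_x)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Near a block of $\cU$ the event (a) does not occur. So each site has a neighbour that is not dirty, and a lattice geodesic contains fewer than $2d$ consecutive dirty sites. Each such run can be bypassed along one of the $2d$ disjoint paths. Hence two slots of $A$ within block distance $1$ of this block are joined by a safe path of length at most $C$ times one plus their distance.

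For the general case take a straight path of blocks and divert it along the exterior boundaries of the holes it meets. These holes have diameter at most $CN_x\sqrt r$.

(ii) Suppose that the walk is in a block of $\cU$. Free steps have total rate at most $2dS$. So with probability at least $\frac12$ the walk makes fewer than $\ell/2$ free steps in the next time interval of length $\beta$. As (c) does not occur, it then makes fewer than $\ell$ steps in all. It therefore visits $U$ without leaving the adjacent blocks.

Now divide the ball of radius $r\ell$ into shells of width $C\ell N_x\sqrt r$. In the middle part of each shell the walk must enter $\cU$. The strong Markov property gives the claim.
\end{proof}

We decompose the Green function at the visits to $U$. Define
\[
R^\circ=\sum_{n\geq0}1_{A\setminus U}(zM1_{A\setminus U})^n,\qquad B=1_U+R^\circ zM1_U,\qquad B'=1_U+1_UzMR^\circ,\qquad K_z=1_UzMB.
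\]
Here $B$ is the discounted hitting distribution of $U$, and $B'^{\,T}$ is that of the reversed walk. The matrix $K_z$ is the discounted kernel of successive visits to $U$. Block inversion gives
\begin{equation}\label{eq:decomp}
R=R^\circ+B(1-K_z)^{-1}B',\qquad1_A-B1=(1-z)R^\circ1,
\end{equation}
where $1$ is the constant vector. The second identity has an analogue for $B'^{\,T}$.

\begin{lem}[Traps]\label{lem:traps}
Assume \eqref{eq:H}. Then $\E R^\circ(i,j)\leq C_n\eta\,(1+|j-i|/\ell)^{-n}$ for all $n$.
\end{lem}
\begin{proof}
Let $i\in x$, $j\in y$ and $r=|y-x|/\ell$. The entry $R^\circ(i,j)$ is at most $R(j,j)$ times the probability of reaching $j$ before $U$. By Lemma \ref{lem:geometry}(ii),
\[
R^\circ(i,j)\leq C\,1_{y\notin\cU}\,e^{-c\sqrt r/N_x}\,R(j,j).
\]
This is also true on the exceptional event. The prefactor is increasing in $\Gamma$, so Lemma \ref{lem:rep}(iii) allows us to drop $R(j,j)$ in the expectation. Finally $e^{-c\sqrt r/N_x}\le C_nN_x^{2n}(1+r)^{-n}$, and $\E[1_{y\notin\cU}N_x^{2n}]\leq C_n\eta$ by the proof of Lemma \ref{lem:holes}.
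\end{proof}

\subsection{Proving the Infrared Bound}\label{sec:ir}

\begin{prp}[Conditional infrared bound]\label{prp:ir}
Assumption \eqref{eq:H} implies the upper bound in \eqref{eq:ir}.
\end{prp}
\begin{proof}
Take $f$ and $v$ as in Lemma \ref{lem:rep}. Write $\Av$ for the average over $\Pp$, $x\in\Lambda$ and $\tau\in[0,\beta)$.

\emph{Energy.} Between the jumps of $\Gamma$ we have
\[
-\partial_\tau v_i=f_i-hv_i+\tfrac12\sum_{j\in A_\tau,\,j\sim i}(v_j-v_i)\qquad(i\in A_\tau).
\]
Forced steps permute the entries of $v$, and $\|v(\beta-)\|_2\leq\|v(0)\|_2$. Integrating $\partial_\tau\|v\|_2^2$ over a period therefore gives
\begin{equation}\label{eq:energy}
\Av\epsilon\leq\chi(k),\qquad\epsilon_x=\frac1{2S}\Big(h\sum_{i\in x}|v_i|^2+\frac12\sum_\mu\sum_{i\in x,\,j\in x+\mathbf e_\mu}|v_i-v_j|^2\Big),
\end{equation}
where only marked slots are summed. Put $e_x=\sum_y(1+|x-y|)^{-d-1/2}\epsilon_y$, so that $\Av e\leq C\chi(k)$. Suppose that $i$ lies within distance $l\geq1$ of $x$, and that a path of marked slots of length at most $l$ joins $i$ to $j$. Then Cauchy--Schwarz gives
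\begin{equation}\label{eq:path}
h|v_i|^2+|v_i-v_j|^2\leq Cl^{d+3/2}e_x .
\end{equation}

\emph{Extension across the obstacles.} Call $x$ \emph{regular} if $x\in\cU$ and neither $x$ nor any of its neighbours is dirty. Let $W_x=0$ for regular $x$, $W_x=1$ for the other $x\in\cU$, and $W_x=\ell^{d+3/2}N_x^C$ for $x\notin\cU$, with $C$ large. By Lemma \ref{lem:holes},
\begin{equation}\label{eq:W}
\E W_x\leq C\lambda+C\beta^{2d+3/2-d^2}\leq Cp .
\end{equation}
The last step is equivalent to $(d-3)(d+\frac12)\geq0$.

If all slots of $x$ lie in $U$, let $\tilde v_x$ be the mean of $v$ over them. Otherwise let $\tilde v_x$ be the value of $v$ at a nearest slot of $U$, or $0$ if $U=\emptyset$. Let $D=(\sqrt h,\sqrt S\,\nabla)$ with forward differences, so that $D^*D$ is the Fourier multiplier $E$. For regular $x$, Jensen's inequality gives $|D\tilde v(x)|^2\leq\epsilon_x$. For the other sites, Lemma \ref{lem:geometry} and \eqref{eq:path} give
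\[
|D\tilde v(x)|^2+\max_{i\in x}\sum_jB(i,j)|v_j-\tilde v_x|^2\leq CW_xe_x .
\]
Stopping the walk at its first visit to $U$ shows that $|v-Bv|\leq\beta R^\circ1$. Hence
\begin{equation}\label{eq:site}
\Big|\frac1{2S}\sum_{i\in x}v_i-(1-\zeta_x)\tilde v_x\Big|\leq C\sqrt{W_xe_x}+\beta\sum_{i\in x}(R^\circ1)_i,\qquad\zeta_x=1-\frac1{2S}\sum_{i\in x}(B1)_i .
\end{equation}
Notice that $0\leq\zeta_x\leq\min(1,W_x)$. By Lemma \ref{lem:traps}, the term containing $R^\circ$ has mean at most $C\beta\ell^d\eta\leq Cp$.

\emph{Duality.} We multiply by $\bar f$ and average. Since $D^*Df=E(k)f$ and $|Df|^2=E(k)$,
\[
|\Av\bar f\tilde v|\leq E(k)^{-1/2}\Av|D\tilde v|\leq(1+C\sqrt p)\sqrt{\chi(k)/E(k)} .
\]
Writing $f\zeta=D^*DE^{-1}(f\zeta)$, we obtain in the same way
\[
|\Av\bar f\zeta\tilde v|\leq C\sqrt{\chi(k)\hat\Xi(k)},\qquad\hat\Xi(k)=\Av\big[(1+W)\,|DE^{-1}(f\zeta)|^2\big].
\]
Neither $W$ nor $\zeta$ depends on $k$, and $\E[(1+W_0)\zeta_y\zeta_{y'}]\leq Cp$ for all $y,y'$ by \eqref{eq:W}. For $L^{-2}\leq h\leq1$ the lattice Green function obeys the standard bounds $E^{-1}(x)\leq Cg(x)$ and $|DE^{-1}(x)|\leq C(1+|x|)^{1-d}$. Expanding the square, we find that $\hat\Xi$ is the Fourier transform of a function with
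\[
|\Xi(x)|\leq Cp\sum_y(1+|y|)^{1-d}(1+|y-x|)^{1-d}\leq Cp\,g(x).
\]
Collecting the terms and using $E\leq C$, we get
\[
\chi\leq X\sqrt\chi+Cp,\qquad X=(1+C\sqrt p)E^{-1/2}+C\hat\Xi^{1/2}.
\]
Therefore $\chi\leq X^2+Cp\leq E^{-1}+\hat\Theta$, with $\Theta=C\sqrt p\,E^{-1}+Cp^{-1/2}\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ir}]
\emph{Sum rules.} Expanding in eigenvectors of $H$ gives positive measures $\mu_k$ on $\mathbb R$ with
\[
\int\di\mu_k=\chi(k),\qquad\int\omega\,\di\mu_k=q,\qquad\int\phi(\omega)\,\di\mu_k=\hat G(k),\qquad\phi(\omega)=\frac\omega{e^{\beta\omega}-1}.
\]
The second moment of $\mu_k$ is the expectation of a double commutator, namely
\[
\int\omega^2\,\di\mu_k=hq+\frac{\varepsilon(k)}S\big\langle S^3_0S^3_{\mathbf e_1}+S^1_0S^1_{\mathbf e_1}\big\rangle\leq E(k).
\]
Here we used $S_0\cdot S_{\mathbf e_1}\leq S^2$ and $G\geq0$. Cauchy--Schwarz now gives $q^2\leq\chi E$. This is Bogoliubov's inequality, and it is the lower bound in \eqref{eq:ir}.

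Assume \eqref{eq:H}. After adding $2\lambda/(SE)$ to $\hat\Theta$, Proposition \ref{prp:ir} gives
\begin{equation}\label{eq:width}
\int(\omega-E)^2\,\di\mu_k\leq E-2qE+E^2\chi\leq E^2\hat\Theta .
\end{equation}
For $\omega\geq E/2$ we have $\phi(\omega)\leq\phi(E/2)\le\beta^{-1}$. For $\omega<E/2$ we have
\[
\phi(\omega)\leq\beta^{-1}+\max(-\omega,0)\leq\Big(\frac4{\beta E^2}+\frac1E\Big)(\omega-E)^2 .
\]
Also $\phi(\omega)\geq\beta^{-1}-\omega/2$ for all $\omega$. Therefore
\begin{equation}\label{eq:Ghat}
\frac{q^2}{\beta E}-\frac12\leq\hat G\leq\frac1{2(e^{\beta E/2}-1)}+\Big(E+\frac5\beta\Big)\hat\Theta .
\end{equation}

\emph{Improving \eqref{eq:H}.} By \eqref{eq:Ghat}, $\hat G\leq(\beta E)^{-1}+C\hat\Theta$. So the second inequality of \eqref{eq:H} holds with $C\beta^{-3/4}$ in place of $\beta^{-2/3}$.

For the first inequality we use $\lambda\leq2SG(0)$ and split the momentum sum at $r=\sqrt{h_*}$. By \eqref{eq:Ghat} and \eqref{eq:mean},
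\[
\frac1{|\Lambda|}\sum_{|k|\leq r}\hat G(k)\leq C_2p+C\beta^{-d/4}r^d=(C_2+o(1))\,p\qquad(\beta\to\infty).
\]
Here $C_2$ comes from the first term of the upper bound in \eqref{eq:Ghat}, so it does not depend on $C_1$.

For the large momenta we use the energy. Since $\tr e^{-\beta H}\geq1$, the quantity $\beta\langle H\rangle$ is at most the entropy of the Gibbs state. By subadditivity over the slots, this entropy is at most $C|\Lambda|p\log\beta$. We also have
\[
(\sigma^-_i-\sigma^-_j)(\sigma^+_i-\sigma^+_j)=1-T_{ij}+2n_in_j .
\]
Together with Cauchy--Schwarz over the slots and \eqref{eq:nn}, this gives
\[
\frac1{|\Lambda|}\sum_{|k|>r}\hat G(k)\leq\frac C{r^2}\big\langle(S^-_0-S^-_{\mathbf e_1})(S^+_0-S^+_{\mathbf e_1})\big\rangle\leq\frac C{r^2}\Big(\frac{p\log\beta}\beta+p^2\Big)=o(p).
\]
Choose $C_1=8SC_2$. For large $\beta$, \eqref{eq:H} then implies \eqref{eq:H} with both right-hand sides halved.

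\emph{Continuity.} By Lemma \ref{lem:rep}(i), $\sum_xG(x)\leq z/(1-z)$. At $h=h_*$ we have $z=e^{-\log^2\beta}$, so \eqref{eq:H} holds there. In finite volume the set of $h\in[L^{-2},h_*]$ satisfying \eqref{eq:H} is closed. We have just shown that it is also open. Hence \eqref{eq:H} holds on the whole interval.
\end{proof}

\subsection{Removing the Field}\label{sec:limit}
From now on $\beta\geq\beta_0$ is fixed, $\tau=0$, and constants may depend on $\beta$. They never depend on $L$ or $h$. We run the walk in the periodic environment on $\mathbb V=\Z^d\times\{1,\dots,2S\}$. This turns $B,B',K_z$ into kernels on $\mathbb V$, whose periodizations are the matrices on the torus.

A stationary random kernel $F$ on $\mathbb V$ is \emph{local} if $\|F(i,j)\|_{L^n(\Pp)}\leq C_n(1+|j-i|)^{-n}$ for all $n$. A \emph{weight} is a stationary field $w\geq1$ with all moments finite. A \emph{divergence} is a field of the form $F1-F^T1$ with $F$ local.

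We attach each slot $i\notin U$ to a nearest slot $\hat\imath\in U$, breaking ties lexicographically. Set
\[
\sL=1_U-K_z+\sum_{i\notin U}(1+|\hat\imath-i|)^{-d-1}(\delta_i-\delta_{\hat\imath})(\delta_i-\delta_{\hat\imath})^T .
\]
On the exceptional event let $\sL$ be the graph Laplacian of $\mathbb V$. The operator $-\sL$ is a bounded Markov generator with killing. An excursion along the added edges returns to its starting point. So $\sL^{-1}=\int_0^\infty e^{-t\sL}\di t$ agrees with $(1-K_z)^{-1}$ on $U\times U$. By Lemmas \ref{lem:holes} and \ref{lem:geometry}, the kernels $\sL$, $B$, $B'$ and the undiscounted kernel $K_1$ are local.

\begin{lem}[Ellipticity]\label{lem:elliptic}
There is a weight $w$ such that, for all finitely supported $u$,
\begin{equation}\label{eq:elliptic}
\Re(u,\sL u)\geq\sum_{i\sim j}w_i^{-1}|u_i-u_j|^2 .
\end{equation}
\end{lem}
\begin{proof}
Put $u'=Bu$ and $t_0=\beta^{-d^2}$. The vector $(1-zM)u'$ vanishes off $U$ and equals $(1-K_z)u$ on $U$. Doubly stochastic matrices are contractions in $\ell^2$, so
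\begin{align*}
\Re(u,(1_U-K_z)u)=\Re(u',(1-zM)u')&\geq\tfrac12\big(\|u'\|^2-\|M_{0,t_0}^Tu'\|^2\big)\\
&=\tfrac14\sum_{i,j}(M_{0,t_0}M_{0,t_0}^T)(i,j)\,|u'_i-u'_j|^2 .
\end{align*}
Let $i\sim j$ be an edge of a safe path. Since (b) does not occur there, both slots stay marked during $[0,t_0]$. The last matrix entry is then at least $M_{0,t_0}(i,j)M_{0,t_0}(j,j)\geq c$.

Given any $i\sim j$ with $i\in x$, join $i$ to $j$ by the added edges and a safe path. By Lemma \ref{lem:geometry}(i) this path has length at most $CN_x^C$. Summing as in \eqref{eq:path} gives the claim with $w_i=CN_x^C$.
\end{proof}

\begin{lem}[Drift]\label{lem:drift}
There is a local $\mathbb R^d$-valued kernel $I$ such that, outside the exceptional event,
\[
\sum_jK_1(i,j)(j-i)=(I1-I^T1)_i-\frac{J(x)}{2S}\qquad(i\in x).
\]
\end{lem}
\begin{proof}
For $i\in U$ and $j\in y$, let $2S\,I_\mu(i,j)$ be the expected net number of steps from $y$ to $y+\mathbf e_\mu$ made by the walk from $i$ before its next visit to $U$.

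On the torus $M$ is a finite doubly stochastic matrix. So from each slot of $A$ the walk visits $U$ either almost surely or never. In the second case it never enters $\cU$. The slots of this second kind in a hole $\cK$ thus form a finite invariant set $A_\cK$. For $i\in A_\cK$, define $I(i,\cdot)$ as above, using one period of the walk started uniformly in $A_\cK$. This walk has mean displacement zero. Let all other rows of $I$ vanish. Then $I1$ is the left-hand side of the claim.

The excursions from $U$ and the sets $A_\cK$ together make up the invariant counting measure on $A$. So $2S(I^T1)_j$ is the mean current at $y$ during one period, when one walk starts from each marked slot. Free steps cancel in this current, because the density stays equal to $1$. Forced steps contribute $-J(y)$. This proves the identity.

The expected number of steps at $y$ per period, summed over all these walks, is at most $C$ plus twice the number of bridges at $y$. This has all moments by Lemma \ref{lem:bridges}. By time reversal, the part due to the excursion from $i\in U$ is weighted by the probability that the reversed walk first visits $U$ at $i$. Locality follows from Lemmas \ref{lem:geometry}(ii) and \ref{lem:holes}. For $i\in A_\cK$ it follows from Lemma \ref{lem:holes}, since $I(i,\cdot)$ is supported in $\cK$.
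\end{proof}

Now fix a plus state. The entries of all these random objects, and those of the torus matrix $R$, are tight. Along further subsequences they converge jointly in law, first as $L\to\infty$ and then as $h\downarrow0$. The limits are stationary. They inherit locality, the bound on $J$ in Lemma \ref{lem:bridges}, and Lemmas \ref{lem:elliptic} and \ref{lem:drift}. Put
\[
\tilde R(x)=\frac1{2S}\sum_{i\in0,\,j\in x}(B\sL^{-1}B')(i,j).
\]
We claim that after each of the two limits
\begin{equation}\label{eq:limit}
G(x)=\E\tilde R(x)+O(|x|^{-d})\quad(x\neq0),\qquad B\sL^{-1}B'\leq R\quad\text{entrywise}.
\end{equation}

At fixed $h$ this follows from \eqref{eq:decomp} and Lemma \ref{lem:traps}, because $\sum_nK_z^n$ converges geometrically and the kernels are local. For $h\downarrow0$ we use the integral \eqref{eq:integral} of the Appendix. By Proposition \ref{prp:hom}(i), its part $s\leq s_0$ has mean at most $Cs_0^{d/2-1}$, uniformly in $h$. For $s\geq s_0$ we have $0\le Y_s\leq1$. By the Neumann series and locality, $Y_s$ is then approximated in $L^1$, uniformly in $h$, by continuous functions of finitely many entries. This proves \eqref{eq:limit}.

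In particular, Proposition \ref{prp:hom}(i) already gives $0\leq G(x)\leq Cg(x)$ in the plus state.

\subsection{Evaluating the Asymptotics}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The bound on $m=Sq$ is contained in Theorem \ref{thm:ir}. We check the hypotheses of Proposition \ref{prp:hom}(ii) for the limiting environment.

By \eqref{eq:decomp} and Lemma \ref{lem:traps}, $1_A-B1\ge0$ has mean $O(h)$. The same is then true of $1_U-K_z1=1_U\big((1-z)+zM(1_A-B1)\big)$, and of the corresponding column sums. So in the limit $B1=B'^{\,T}1=1_A$, the kernels $K_z$ and $K_1$ coincide, and the row and column sums of $\sL$ vanish.

For $d\geq3$ the kernel of $\nabla(-\Delta)^{-1}$ is square summable. By Lemma \ref{lem:bridges}, the series $\psi_\mu=\nabla(-\Delta)^{-1}J_\mu$ converges in every $L^n(\Pp)$. Thus $J_\mu=\nabla^*\psi_\mu$ is a divergence. The added edges are symmetric, so their drift is a divergence as well. By Lemma \ref{lem:drift}, so is the drift of $\sL$. Finally $\Pp(i,j\in A)\to q^2$ as $|j-i|\to\infty$, by \eqref{eq:nn} and $G\leq Cg$.

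We obtain a translation invariant random matrix $\Sigma>0$ such that
\begin{equation}\label{eq:conv}
|x|^{d-2}\,\E[1_{\mathcal A}\tilde R(x)]\to q^2\,\E[1_{\mathcal A}\,g_\Sigma(\mathbf n)]\qquad(|x|\to\infty,\ x/|x|\to\mathbf n)
\end{equation}
for every event $\mathcal A$ in the invariant $\sigma$-field $\mathcal I$.

\emph{The matrix $\Sigma$ is deterministic.} Fix slots $i,j$ at different sites, and let $i',j'$ be their translates by a distant $y$. Lemma \ref{lem:rep}(ii), \eqref{eq:four} and Fatou's lemma give
\[
\limsup_{|y|\to\infty}\E|R(i,j)R(i',j')-R(i,j')R(i',j)|\leq G_{ij}^2 .
\]
The second product tends to zero in probability, because each factor has mean $O(g(y))$. So $\limsup_{y}\E[(R(i,j)\wedge t)(R(i',j')\wedge t)]\leq G_{ij}^2$ for every $t$. Average over $y$, apply the ergodic theorem and let $t\to\infty$. This gives $\|\E[R(i,j)|\mathcal I]\|_{L^2}\leq G_{ij}$.

By \eqref{eq:limit}, the random variable $\E[\tilde R(x)|\mathcal I]$ therefore has $L^2$ norm at most $G(x)$ and mean $G(x)-O(|x|^{-d})$. Its variance is $o(|x|^{4-2d})$. Now \eqref{eq:conv} shows that $\E[1_{\mathcal A}g_\Sigma(\mathbf n)]=\Pp(\mathcal A)\,\E g_\Sigma(\mathbf n)$ for all $\mathcal A$ and $\mathbf n$. Hence $g_\Sigma$, and with it $\Sigma$, is deterministic.

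\emph{The amplitude.} Since $G$ has the symmetries of the cubic lattice, $\Sigma$ is a multiple of the identity. We write this multiple as $\beta\rho/S$. Then
\[
\langle S^1_0S^1_x\rangle_+=SG(x)=\frac{m^2}{\beta\rho}\,\frac{c_d+o(1)}{|x|^{d-2}} .
\]
To bound $\rho$, test \eqref{eq:Ghat} with $\varphi_x=\Phi(x/r)$, where $\Phi\geq0$ is smooth, nonzero and compactly supported. Let $L\to\infty$, $h\downarrow0$ and then $r\to\infty$. The terms $\frac12$ and $E\hat\Theta$ contribute $O(r^d)$, while the main terms are of order $r^{d+2}$. We obtain
\[
q^2\leq\frac{m^2}\rho\leq1+C\beta^{-d/4},
\]
where $C$ comes from Theorem \ref{thm:ir} and does not depend on $\beta$. These are the stated bounds on $\rho$.
\end{proof}

\appendix
\section{Appendix: The Green Function of a Divergence-Free Walk}
Central limit theorems for doubly stochastic walks are proved in \cite{KT,Toth18}, following \cite{KV}. We need pointwise asymptotics, for a walk with unbounded jumps and degenerate rates. Step 3 below follows the strategy of \cite{Toth18}. The pointwise information comes from trace norm estimates.

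Let $\sL,B,B'$ be local kernels on $\mathbb V$, with $B,B'\geq0$. Assume that $\sL$ is bounded, has nonpositive off-diagonal entries and nonnegative row and column sums, and satisfies \eqref{eq:elliptic}. Define $\tilde R$ as in Section \ref{sec:limit}, and put $\sQ=s(s+\sL)^{-1}$. Writing $\sQ^{2d}$ as a Laplace transform of $e^{-t\sL}$, we find
\begin{equation}\label{eq:integral}
\tilde R(x)=(2d-1)\int_0^\infty Y_s(x)\,\frac{\di s}{s^2},\qquad Y_s(x)=\frac1{2S}\sum_{i\in0,\,j\in x}(B\sQ^{2d}B')(i,j).
\end{equation}

\begin{prp}\label{prp:hom}
\begin{enumerate}
\item We have $\E Y_s(x)\leq C\min(s^{d/2},|x|^{-d})$, and hence $\E\tilde R(x)\leq C|x|^{2-d}$. The constant depends only on the constants in the hypotheses.
\item Suppose in addition that the row and column sums of $\sL$ vanish, and that the drift $b(i)=-\sum_j\sL(i,j)(j-i)$ is a divergence. Suppose that $B1=B'^{\,T}1=\alpha\in[0,1]$, and that the site averages of $\alpha$ satisfy $\E\bar\alpha_0=q$ and $\E\bar\alpha_0\bar\alpha_x\to q^2$ as $|x|\to\infty$. Then \eqref{eq:conv} holds for a translation invariant random matrix $\Sigma>0$, where $g_\Sigma$ is the Green function of $-\nabla\cdot\Sigma\nabla$ on $\mathbb R^d$.
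\end{enumerate}
\end{prp}

\begin{proof}
\emph{Step 1: Norms.} Stationary kernels carry the trace per volume $\Tr F=\frac1{2S}\sum_{i\in0}\E F(i,i)$. The norms $\|F\|_r=(\Tr|F|^r)^{1/r}$ obey H\"older's inequality \cite{FK}. Kernels between slots and edges are treated as finite matrices of stationary kernels.

Let $w$ be a weight and $\mathsf F$ a deterministic Fourier multiplier. Then $\|w\mathsf F\|_r\leq C\|w\|_{L^r(\Pp)}\|\mathsf F\|_{L^r(\di k)}$ for $r\geq2$. This Kato--Seiler--Simon inequality follows by interpolation between $r=2$ and $r=\infty$. Splitting each entry of $\mathsf F$ into two square roots, we deduce
\begin{equation}\label{eq:kss}
\|w\mathsf Fw'\|_r\leq C\|\mathsf F\|_{L^r(\di k)}\qquad\text{for weights }w,w'.
\end{equation}
For a local kernel $F$, Cauchy--Schwarz gives $F^*F\leq w'$, with the weight
\[
w'_j=1+C\sum_i(1+|j-i|)^{d+1}|F(i,j)|^2 .
\]
If also $F1=0$, then telescoping along geodesics gives $F=F'\nabla$ with $F'$ local. Here $\nabla$ is the gradient of the graph $\mathbb V$.

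Let $s\leq1$ and $\sT=(s+\Re\sL)^{-1/2}$. Then $\sQ=s\sT\mathsf V\sT$ with $\|\mathsf V\|_\infty\leq1$. Put $\mathsf D=(\sqrt s,\nabla)$ and $\mathsf F=(\mathsf D^*\mathsf D)^{-1}\mathsf D^*$. The symbol of $\mathsf F$ is bounded by $C(s+|k|^2)^{-1/2}$. By \eqref{eq:elliptic} the operator $w^{-1/2}\mathsf D\sT$ is bounded uniformly in $s$, and
\begin{equation}\label{eq:factor}
\sT=\mathsf Fw^{1/2}\cdot w^{-1/2}\mathsf D\sT .
\end{equation}
For local $F$ and $d<r<\infty$, \eqref{eq:kss} therefore yields
\begin{gather}
\|F\sT\|_r\leq Cs^{\frac d{2r}-\frac12},\label{eq:FT}\\
\|F\sT\|_r\leq C\quad\text{and}\quad\|\sT F\sT\|_r\leq Cs^{\frac d{2r}-\frac12}\qquad\text{if }F1=0.\label{eq:FT0}
\end{gather}

\emph{Step 2: Proof of (i).} The product $B\sQ^{2d}B'$ consists of contractions and of $4d$ factors of the form $\sqrt sF\sT$ or $\sqrt s\,\sT F$ with $F$ local. By \eqref{eq:FT} with $r=4d$ its trace norm is at most $Cs^{d/2}$. Hence $\E Y_s(x)\leq Cs^{d/2}$. For $s\geq1$ this bound is trivial.

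\emph{The bound $C|x|^{-d}$, and with it the bound on $\E\tilde R$, is asserted and used only when the drift $b$ is a divergence.} This is the case for the limiting environment, as verified at the beginning of the proof of Theorem \ref{thm:main} without using any decay of $G$. The limit $h\downarrow0$ in \eqref{eq:limit} uses only the bound $Cs^{d/2}$.

Let $\partial F$ be the kernel $(j-i)_\mu F(i,j)$. This operation is the derivative of conjugation by $e^{\ii\theta x_\mu}$, up to a factor $\ii$. Local kernels are smooth under this conjugation in every norm $\|\cdot\|_r$ with $r<\infty$. So the product rule holds, and $\partial\sQ=-s^{-1}\sQ(\partial\sL)\sQ$.

The row sums of $\partial\sL$ form a divergence $F1-F^T1$, and
\[
\operatorname{diag}(F1-F^T1)=\big(\operatorname{diag}(F1)-F\big)+\big(F-\operatorname{diag}(F^T1)\big).
\]
Thus $\partial\sL$ is a local kernel with zero row sums plus a local kernel with zero column sums. Using \eqref{eq:FT0} for $n=1$, and \eqref{eq:FT} together with $\|\sT\|_\infty\leq s^{-1/2}$ for $n\geq2$, we get
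\[
\|\sT(\partial^n\sL)\sT\|_r\leq Cs^{\frac d{2r}-\frac n2}\qquad(n\geq1).
\]
Each term of $\partial^d(B\sQ^{2d}B')$ is a product as before, with additional factors $\sT(\partial^n\sL)\sT$ whose orders add up to at most $d$. Apply H\"older's inequality with $r$ equal to the number of factors other than the contractions. This gives $\|\partial^d(B\sQ^{2d}B')\|_1\leq C$. For $s\geq1$ the same bound follows directly from locality. Hence $|x_\mu|^d\,\E Y_s(x)\leq C$ for every $\mu$. Inserting both bounds into \eqref{eq:integral} completes (i).

\emph{Step 3: Central limit theorem.} Let $X_t$ be the process with generator $-\sL$, started at a uniform slot of the origin. Since the column sums vanish, the environment seen from $X_t$ is stationary. For a stationary field $u$ put
\[
\mathcal D(u)=-\frac1{4S}\sum_{i\in0}\sum_{j}\E\,\sL(i,j)|u_j-u_i|^2 .
\]
Applying \eqref{eq:elliptic} to truncations of $u$ on large boxes gives $\Tr(w^{-1}|\nabla u|^2)\leq C\mathcal D(u)$. As $b$ is a divergence, it follows that $|\Tr(b\cdot u)|\leq C\mathcal D(u)^{1/2}$. So the stationary field $u_s=(s+\sL)^{-1}b$ satisfies $s\Tr|u_s|^2+\mathcal D(u_s)\leq C$. The process
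\[
X_t-X_0+u_s(X_t)-u_s(X_0)-s\int_0^tu_s(X_{t'})\,\di t'
\]
is a martingale with variance at most $Ct$. Taking $s=1/t$ gives $\E|X_t-X_0|^2\leq Ct$.

By H\"older's inequality, $\nabla u_s$ is bounded in $L^{3/2}(\Pp)$. Along a sequence $s\to0$ the differences $u_s(j)-u_s(i)$ therefore converge weakly to an additive cocycle $\xi(i,j)$. It has finite energy $\mathcal D$, and $\sum_j\sL(i,j)(j-i+\xi(i,j))=0$. Hence $X_t-X_0+\xi(X_0,X_t)$ is a square integrable martingale with stationary increments.

By the ergodic theorem, its bracket divided by $t$ converges to a matrix $2\Sigma$, and Lindeberg's condition holds. Functions invariant under the walk have $\mathcal D=0$, so $\Sigma$ is translation invariant. Thus, in almost every environment, the martingale obeys the central limit theorem with covariance $2\Sigma$.

It remains to remove $\xi$. As a weak limit of gradients, $\xi(i,i+\mathbf e_\mu)$ has conditional mean zero given the events invariant under the shift by $\mathbf e_\mu$. The mean ergodic theorem along the coordinate directions gives $\E|\xi(i,j)|=o(|j-i|)$.

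The kernel $\sP=\sQ^d$ is the law of $X_{\theta/s}$, where $\theta$ is an independent Gamma variable of shape $d$. By \eqref{eq:FT} with $r=4d$ we have $\|\sP\|_2\leq Cs^{d/4}$. For fixed $a,\delta>0$, Cauchy--Schwarz gives
\[
\E\sum_{|j-i|\leq a/\sqrt s}\sP(i,j)\,1_{|\xi(i,j)|>\delta/\sqrt s}\leq Cs^{d/4}\Big(\sum_{|j-i|\leq a/\sqrt s}\Pp\big(|\xi(i,j)|>\delta/\sqrt s\big)\Big)^{1/2}\longrightarrow0 .
\]
Together with the variance bound, this shows that $\xi$ is negligible. Hence, for each $\kappa\in\mathbb R^d$,
\begin{equation}\label{eq:clt}
\sum_j\sP(i,j)\,e^{\ii\sqrt s\,\kappa\cdot(j-i)}\longrightarrow(1+\kappa\cdot\Sigma\kappa)^{-d}\qquad\text{in probability as }s\to0 .
\end{equation}

\emph{Step 4: Pointwise asymptotics.} Let $\bar\sP$ be the multiplier $(1+k\cdot\Sigma k/s)^{-d}$ on functions that depend only on the site, and zero on their orthogonal complement. Let $\Pi$ project onto those functions of the site whose momenta satisfy $|k|\leq a\sqrt s$. By Plancherel's theorem and \eqref{eq:clt}, $\|(\sP-\bar\sP)\Pi\|_2=o(s^{d/4})$ for each $a$.

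Comparing with $\|\sP\|_2\leq Cs^{d/4}$ and letting $a\to\infty$, we find $\E\int(1+\kappa\cdot\Sigma\kappa)^{-2d}\di^d\kappa<\infty$. In particular $\Sigma>0$ almost surely, and $s^{-d/4}\|\bar\sP(1-\Pi)\|_2$ is small for large $a$. Replacing $\mathsf F$ by $(1-\Pi)\mathsf F$ in \eqref{eq:factor} gives $\|\sP(1-\Pi)\|_2\leq Ca^{-3/4}s^{d/4}$ for small $s$. Altogether $\|\sP-\bar\sP\|_2=o(s^{d/4})$.

The kernels $B-\alpha$ and $(B'-\alpha)^T$ have zero row sums. So \eqref{eq:FT0} gives $\|(B-\alpha)\sP\|_2+\|\sP(B'-\alpha)\|_2=o(s^{d/4})$. Therefore
\[
\|B\sP^2B'-\alpha\bar\sP^2\alpha\|_1=o(s^{d/2}).
\]
Put $\varphi_\Sigma(y)=(2\pi)^{-d}\int e^{\ii\kappa\cdot y}(1+\kappa\cdot\Sigma\kappa)^{-2d}\di^d\kappa$, and notice that $\sup_y|\varphi_\Sigma(y)|$ is integrable. Uniformly in $x$, we have shown that
\[
s^{-d/2}\,\E[1_{\mathcal A}Y_s(x)]=\E\big[1_{\mathcal A}\,\bar\alpha_0\bar\alpha_x\,\varphi_\Sigma(\sqrt s\,x)\big]+o(1).
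\]

The covariances of $\bar\alpha$ tend to zero, so $\bar\alpha_x\to q$ weakly in $L^2(\Pp)$ as $|x|\to\infty$. For an integrable invariant $Z$ this gives first $\E[Z\bar\alpha_0]=q\,\E Z$, and then $\E[Z\bar\alpha_0\bar\alpha_x]\to q^2\,\E Z$. Now put $s=t/|x|^2$ in \eqref{eq:integral} and let $|x|\to\infty$ with $x/|x|\to\mathbf n$. By (i), the integrand is dominated by $Ct^{-2}\min(t^{d/2},1)$. We conclude that
\[
|x|^{d-2}\,\E[1_{\mathcal A}\tilde R(x)]\longrightarrow q^2\,\E\Big[1_{\mathcal A}\,(2d-1)\int_0^\infty t^{d/2-2}\varphi_\Sigma(\sqrt t\,\mathbf n)\,\di t\Big]=q^2\,\E[1_{\mathcal A}\,g_\Sigma(\mathbf n)].\qedhere
\]
\end{proof}

\end{document}
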